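\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Disc}{Disc}

\title{On secondary terms in the Cohen--Lenstra moments of function fields}
\author{Claude}
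\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the moments of class groups of imaginary quadratic extensions of $\fq(T)$. For every finite abelian group $A$ of odd squarefree exponent, and for $q$ large in terms of $A$, we obtain an asymptotic formula for the $A$-moment with an explicit term of order $X^{5/6}$ and an error $\mathcal{O}(X^{5/6-\delta})$. This term is negative if $3$ divides $\abs{A}$ and zero otherwise. In particular, we find the secondary term of each moment of the $3$-torsion. Such a term was previously known only for the first moment, which counts cubic fields.

We do not parametrise the objects being counted. Instead, we show that in a range of slope greater than $1/3$, all unstable homology of the relevant Hurwitz spaces comes from copies of the Hurwitz space of cubic covers. The proof combines Garland's method with a nilpotence argument in the homology of braid groups.
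\end{abstract}
\maketitle

\section{Introduction}
Let $A$ be a finite abelian group of odd order. The heuristics of Cohen and Lenstra \cite{CL} predict that the class group of an imaginary quadratic field has on average one surjection onto $A$. This average is called the $A$-moment. For $A=\Z/3\Z$, the problem amounts to counting cubic fields, and it was solved by Davenport and Heilbronn \cite{DH}.

The convergence in their theorem is slow. Roberts \cite{Roberts} conjectured that this is caused by a negative secondary term of order $X^{5/6}$, where $X$ bounds the discriminant. The existence of this term was established by Bhargava, Shankar and Tsimerman \cite{BST} and by Taniguchi and Thorne \cite{TT}, both for cubic fields and for the $\Z/3\Z$-moment. For cubic extensions of $\fq(T)$, it was obtained by Kural \cite{Kural} and by Ahlquist \cite{A1}, following work of Zhao \cite{Zhao}. Ahlquist \cite{A2} has since reduced the error term to $\mathcal{O}(X^{1/2+\epsilon})$. All of these proofs rest on the parametrisation of cubic rings by binary cubic forms.

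Over function fields, the main terms of the other moments are also known. Let $q$ be odd, let $n=2g+1$ and write $X=q^n$. We denote by $\mathcal{D}_n$ the set of monic squarefree polynomials $D\in\fq[T]$ of degree $n$, and by $\Cl(D)$ the class group of $\fq[T,\sqrt D]$. Building on work of Ellenberg, Venkatesh and Westerland \cite{EVW}, Landesman and Levy \cite{LL} proved that if $q$ is large and coprime to $\abs{A}$, then
\begin{equation}\label{LLeq}
\sum_{D\in\mathcal{D}_n}\#\Sur(\Cl(D),A)=w(A)\big(1-q^{-1}\big)X+\mathcal{O}\big(X^{1-c_A}\big),\qquad w(A):=\#\Hom\big({\wedge^2}A,\fq^*\big),
\end{equation}
for some $c_A>0$. Ma \cite{Ma} recently showed that any $c_A<1/(4r+6)$ is admissible, where $r$ is the rank of $A$, and found better values for some small groups by machine computation. To our knowledge, no secondary term has been established for any $A\neq\Z/3\Z$, over $\mathbb{Q}$ or over $\fq(T)$.

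Our main result determines the left-hand side of \eqref{LLeq} beyond the order $X^{5/6}$. Define
\begin{equation}\label{Cdef}
C(g)=\frac{q^{1/6}}{3}\sum_{\rho^3=1/q}\big(q^{1/3}\rho\big)^{g}\,\frac{1+\rho}{1-\rho}\prod_P\left(1-\rho^{5\deg P}-2\rho^{6\deg P}+\rho^{8\deg P}+\rho^{9\deg P}\right),
\end{equation}
where $\rho$ runs over three complex numbers and $P$ over the monic primes of $\fq[T]$. This is a real number which depends on $g$ only modulo $3$.

\begin{theorem}\label{mainthm}
Let $A$ be a finite abelian group whose exponent is odd and squarefree. There are $\delta>0$ and $q_0$, depending only on $A$, such that for every prime power $q\geq q_0$ coprime to $6\abs{A}$,
\begin{equation*}
\sum_{D\in\mathcal{D}_n}\#\Sur(\Cl(D),A)=w(A)\left(\big(1-q^{-1}\big)X-\frac{\abs{A[3]}-1}{2}\,C(g)X^{5/6}\right)+\mathcal{O}\big(X^{5/6-\delta}\big).
\end{equation*}
\end{theorem}

The product in \eqref{Cdef} is $1-\rho^2+\mathcal{O}(1/q)$. Thus, as $q\to\infty$, the constant $C(g)$ is asymptotic to $q^{1/6}$, $q^{-1/2}$ or $2q^{-1/6}$ for $g\equiv0,1$ or $2$ modulo $3$, respectively. In particular, it is positive for large $q$.

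Summing over the subgroups of $(\Z/3\Z)^r$ gives the secondary term in the $r$th moment of $\abs{\Cl(D)[3]}$. For instance, if $q\equiv2\bmod3$ is odd and large, then
\begin{equation*}
\sum_{D\in\mathcal{D}_n}\abs{\Cl(D)[3]}^2=6\big(1-q^{-1}\big)X-8\,C(g)X^{5/6}+\mathcal{O}\big(X^{5/6-\delta}\big).
\end{equation*}
For $q\equiv1\bmod 3$, the coefficients $6$ and $8$ become $8$ and $16$. We also remark that a heuristic of Hough \cite{Hough} suggests a secondary term of size $X^{1/2+1/k}$ for the number of ideal classes of odd order $k$. Theorem \ref{mainthm} shows that over $\fq(T)$ there is a larger one when $k=15,21,33,\dots$.

The case $A=\Z/3\Z$ is an input to the proof. It requires a condition at every prime, so it is not contained in the theorems of \cite{A1,A2}, and we prove it for all $q$ coprime to $6$.

\begin{theorem}\label{cubicthm}
If $q$ is coprime to $6$, then
\begin{equation*}
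\sum_{D\in\mathcal{D}_n}\big(\abs{\Cl(D)[3]}-1\big)=\big(1-q^{-1}\big)X-C(g)X^{5/6}+\mathcal{O}\big(X^{3/4+\epsilon}\big).
\end{equation*}
\end{theorem}

The passage to general $A$ is topological. The braid group $B_n$ acts on $\Z^n$, the generator $\sigma_i$ replacing $(u_i,u_{i+1})$ by $(2u_i-u_{i+1},u_i)$. Let $L$ be the sublattice on which the alternating sum of the coordinates vanishes. It has a basis $h_1,\dots,h_{n-1}$, where $h_i$ is the sum of the $i$th and $(i+1)$st standard vectors, and a symplectic form given by $\langle u,h_i\rangle=u_i-u_{i+1}$. This is the monodromy representation on the first homology of the curves $y^2=D$. Let $\widehat A$ be the character group of $A$. For $h\in L$ and $f=(a,\chi)\in E:=A\times\widehat A$, we define a unitary operator on $\cF:=\C[L\otimes A]$ by
\begin{equation}\label{Thetadef}
\Theta(h,f)[u]=\chi\big(2\langle u,h\rangle\big)\,[u+h\otimes a].
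\end{equation}
We call $f$ \emph{isotropic} if $\chi(a)=1$. In this case $\Theta(\cdot,f)$ is a representation of $L$, and we write $\cF_f$ for its space of fixed vectors. Let $\cN_A$ be the orthogonal complement of the sum of the $\cF_f$ over all isotropic $f\neq0$. It is a representation of $B_n$.

\begin{theorem}\label{topthm}
Let $A$ have odd squarefree exponent and suppose that $\abs{A}\geq5$. There are $\lambda>1/3$ and $c$, depending only on $A$, such that $H_d(B_n,\cN_A)=0$ for all odd $n$ and all $d<\lambda n-c$.
\end{theorem}

The slope $1/3$ corresponds to the exponent $5/6$, and Theorem \ref{cubicthm} shows that the conclusion fails for $\abs{A}=3$. We do not treat real quadratic extensions, or groups whose exponent is not squarefree, and we have not tried to optimise $\delta$.

\subsection{Outline}
Section \ref{prelch} sets up the chain complexes that we use for braid groups. In Section \ref{cubicch}, which is independent of the rest, we prove Theorem \ref{cubicthm} by counting binary cubic forms.

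The next three sections contain the proof of Theorem \ref{topthm}. In Section \ref{koszulch}, we apply Garland's method to the Koszul complex of the ring of components of the Hurwitz spaces. In Section \ref{linech}, we deduce that the only obstruction to passing the slope $1/3$ is a space of classes of degree two on six strands. Each such class has a type $f\in E$, and we show that if $\abs{A}\geq5$, then the classes of type zero are controlled by those of nonzero type. In Section \ref{newch}, we prove that classes of nonzero type act locally nilpotently on the part of the homology that we are interested in.

Finally, in Section \ref{momentch}, we decompose $\cF$ according to the isotropic subgroups of $E$. Those of order $\abs{A}$ give the main term, those of order $\abs{A}/3$ give the secondary term, and Theorem \ref{topthm} handles the others.

\subsection{Relation to earlier work}
The Koszul complex of the ring of components was introduced in \cite{EVW}. Our way of transferring vanishing lines between modules follows Randal-Williams \cite{RW} and Galatius, Kupers and Randal-Williams \cite{GKRW}. The principle that an element which is moved by conjugation must act nilpotently is central to the computation of the stable homology in \cite{LL}. For $A=\Z/3\Z$, the class on six strands was found by \c{S}tefan and Vay \cite{SV}, and Chang \cite{Chang} related it to the secondary term for cubic fields. Ma \cite{Ma} observed in computations that groups with $3$-torsion have a different pattern of stability, and tried removing the contribution of the cubic case from the data. The spaces $\cF_f$ appear in the work of Montealegre-Mora and Gross \cite{MG} on the Weil representation.

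\subsection{Conventions}
Implied constants may depend on $q$, $A$ and $\epsilon$, except in the description of $C(g)$ for large $q$ above. The exponent $N$ of $A$ is always odd and squarefree. Complexes carry a homological \emph{degree} $d$ and a \emph{weight} $n$, which counts strands, and $H_{d,n}$ denotes homology in bidegree $(d,n)$. A complex \emph{has the line} $(\lambda,c)$ if $H_{d,n}=0$ for $d<\lambda n-c$. Tensor products over differential graded algebras are derived.

\section{Preliminaries}\label{prelch}
\subsection{Monodromy}
Let $\cG_m$ be the image of $B_m$ in $\GL_m(\Z/N\Z)$. On the module spanned by the coordinate functions $e_1,\dots,e_m$, it preserves the linear form $\varepsilon$ with $\varepsilon(e_i)=1$ and the alternating form with $\langle e_i,e_j\rangle=1$ for $i<j$. Put $b=e_1-e_2+e_3-\cdots$. If $m$ is odd, then $b$ spans the radical and $\varepsilon(b)=1$. If $m$ is even, then the form is symplectic and $\varepsilon=\langle b,\cdot\rangle$.

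By a theorem of A'Campo \cite{AC}, see also \cite[Theorem 3.3]{BM}, the image of $B_m$ over $\Z$ contains the level two subgroup of $\Sp_{m-1}(\Z)$ if $m$ is odd, and that of the stabiliser of $b$ in $\Sp_m(\Z)$ if $m$ is even. Hence $\cG_m$ is the full group preserving $\varepsilon$ and $\langle\cdot,\cdot\rangle$. It follows that $\cG_m$ is a product over the primes dividing $N$, and that the stabiliser of $e_m$ is $\cG_{m-1}$.

\subsection{Yetter--Drinfeld modules}
Let $G$ be the group of maps $y\mapsto a\pm y$ from $A$ to itself. A \emph{Yetter--Drinfeld module}, or YD module, is a complex representation $Y=\bigoplus_{h\in G}Y_h$ of $G$ such that $gY_h=Y_{ghg^{-1}}$. We say that the vectors in $Y_h$ have monodromy $h$. These modules form a semisimple braided category, with braiding $y\otimes y'\mapsto hy'\otimes y$ for $y\in Y_h$. Braid groups act on tensor powers of $Y$ through finite quotients, since every simple YD module is a summand of one with a homogeneous basis permuted by $G$.

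Let $V$ have a basis $x_a$, $a\in A$, permuted by $G$ in the natural way, where $x_a$ has monodromy $y\mapsto 2a-y$. Then $V^{\otimes n}=\C[A^n]$, with the action of $B_n$ from the introduction. We make the standard basis orthonormal.

A vector has \emph{type} $f=(a,\chi)\in E$ if its monodromy is translation by $a$ and the translations act on it through $\chi$. A YD module whose monodromies are translations is spanned by vectors having a type. A nonzero vector of type $f\neq0$ generates a two-dimensional simple module $W_f$, with a basis of types $f$ and $-f$. If $f$ is isotropic, then the braiding on $W_f\otimes W_f$ just exchanges the factors.

\subsection{The cobar construction}
Let $Y$ be a finite sum of finite-dimensional YD modules, each with a positive degree and a positive weight. We refer to its elements as \emph{letters}, and we always give $V$ bidegree $(1,1)$. The tensor algebra $\sT(Y)$ is a Hopf algebra in the braided category, with the Koszul sign rule, in which letters are primitive. It may carry a differential sending letters to primitive elements. We write $\Delta_{i,j}$ for the components of the coproduct of $\sT(V)$, so that
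\begin{equation}\label{coprod}
\Delta_{1,k}=1-\sigma_1+\sigma_1\sigma_2-\dots\pm\sigma_1\cdots\sigma_k,\qquad \Delta_{k,1}=1-\sigma_k(\Delta_{k-1,1}\otimes1).
\end{equation}

Let $\Omega(Y)$ be the cobar construction of $\sT(Y)$. It is the differential graded algebra spanned by symbols $[u_1|\cdots|u_k]$, of degree $\sum(\deg u_i-1)$, whose \emph{blocks} $u_i$ are nonempty words. The product is concatenation. The differential splits a block using the coproduct, or applies the differential of $\sT(Y)$. If the latter vanishes, then the part of $\Omega(Y)$ with $m$ letters is the Fox--Neuwirth chain complex of $B_m$ with coefficients in $Y^{\otimes m}$, the degree of each letter being lowered by one; see \cite[Section 4]{ETW}. This complex is defined functorially for any representation of $B_m$, consists of $2^{m-1}$ copies of it, and computes its homology. We may always remove the differential of $\sT(Y)$ by filtering according to $\sum\deg u_i$.

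The next lemma is a braided form of the brace operations of \cite{Kad}.

\begin{lemma}\label{substlemma}
For $1\leq i\leq m$, let $\theta_i$ be a map of YD modules from $W_i$ to the cycles of bidegree $(d_i,n_i)$ in $\Omega(Y)$, where $n_i>0$. Give $W_i$ bidegree $(d_i+1,n_i)$, and let $\Omega'$ be the part of $\Omega(Y\oplus W_1\oplus\dots\oplus W_m)$ with exactly one letter from each $W_i$. There is a chain map of $\Omega(Y)$-bimodules $\Omega'\to\Omega(Y)$ which replaces a block $[w]$, $w\in W_i$, by $\theta_i(w)$. On underlying tensors, it is obtained by applying the $\theta_i$ and then a linear combination of braids.
\end{lemma}
\begin{proof}
Substituting one letter at a time, we may take $m=1$. Let $\Delta^{(k)}:\sT(Y)\to\sT(Y)^{\otimes k}$ be the iterated coproduct, which is a map of algebras, and let $\theta^k(w)$ be the part of $\theta_1(w)$ with $k$ blocks. We replace the block $uwu'$ by
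\begin{equation*}
\sum_k\Delta^{(k)}(u)\,\theta^k(w)\,\Delta^{(k)}(u').
\end{equation*}
The cobar differential on $\sT(Y)^{\otimes k}$ is the alternating sum of the maps $y\mapsto1\otimes y$, $y\mapsto y\otimes1$ and the $k$ coproducts. By coassociativity, the coproducts commute with multiplication by $u$ and $u'$. The failure of the two outer maps to do so consists of the terms in which a nonempty block without $w$ is split off from $uwu'$ to the left or to the right. Since $\theta_1(w)$ is a cycle, we obtain a chain map.
\end{proof}

We record two consequences. First, applying the lemma to the boundary of $[w_1w_2]$ shows that
\begin{equation}\label{braidcomm}
\beta\alpha=(-1)^{\deg\alpha\deg\beta}(h\alpha)\beta
\end{equation}
in the homology of $\Omega(Y)$, where $h$ is the monodromy of $\beta$. Thus, any two YD submodules of the homology commute as sets.

Second, let $\theta$ be a $G$-invariant class of even degree and trivial monodromy, and take $W_1=\C w$. The subcomplex $\Omega(Y)\otimes\sT(Y)w\otimes\Omega(Y)$ of $\Omega'$ is a shift of the standard bimodule resolution of $\Omega(Y)$. Hence $\theta$ defines a derived bimodule endomorphism of $\Omega(Y)$. It therefore acts naturally on all $\Omega(Y)$-modules $M$, inducing multiplication by $\theta$ on homology. We call such classes \emph{central}, and we write $M/\theta$ for the cone of this action.

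\subsection{Generators}
For a right $\Omega(Y)$-module $M$ in nonnegative weights, let $\Tor(M)$ be the homology of $M\otimes_{\Omega(Y)}\C$. It is computed by the twisted tensor product $M\otimes\sT(Y)$. The module $M$ has a minimal semifree resolution $\Tor(M)\otimes\Omega(Y)$, which can be chosen compatibly with YD structures by semisimplicity. We refer to the elements of $\Tor(M)$ as the \emph{generators} of $M$, and similarly for left modules. If all generators of $M$ satisfy $d\geq\lambda n$, and $M'$ has the line $(\lambda,c)$, then so does $M\otimes_{\Omega(Y)}M'$.

When the weight one part of $Y$ is $V$, the component $\sT(Y)\to\sT(Y)\otimes V$ of the coproduct induces a natural map
\begin{equation}\label{coaction}
\partial:\Tor(M)_{d,n}\to\Tor(M)_{d-1,n-1}\otimes V.
\end{equation}
Up to sign, this is the component in $\Tor(M)\otimes V$ of the differential of the minimal resolution. Indeed, both are the connecting map for the extension of $\C$ by $V$ obtained by truncating $\Omega(Y)$ above weight one.

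\begin{lemma}\label{markedlemma}
Let $W$ be an additional module of letters with zero differential, and let $\Omega_j$ be the part of $\Omega(Y\oplus W)$ with exactly $j$ letters from $W$. Every generator of $\Omega_j$, as a left or right $\Omega(Y)$-module, has the bidegree of an element of $\Omega_j$ with at most $j$ blocks.
\end{lemma}
\begin{proof}
The module $\Omega_j$ is semifree on either side, and we consider the left. We remove the differential of $\sT(Y)$ and filter $\C\otimes_{\Omega(Y)}\Omega_j$ by the number $k\leq j$ of blocks containing a letter from $W$. The graded pieces are sums of twisted tensor products
\begin{equation*}
M_1\otimes\Omega(Y)\otimes M_2\otimes\Omega(Y)\otimes\dots\otimes M_k\otimes\Omega(Y),
\end{equation*}
where $M_i$ is the part of $\sT(Y\oplus W)$ with a given number of letters from $W$. Each $M_i$ is a Hopf module over $\sT(Y)$, and hence a cofree comodule by the fundamental theorem of Hopf modules \cite{Tak}. The homology is therefore concentrated in the part with no blocks other than the $M_i$.
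\end{proof}

\section{Counting cubic forms}\label{cubicch}
In this section we prove Theorem \ref{cubicthm}. By class field theory, there are $(\abs{\Cl(D)[3]}-1)/2$ cubic fields whose discriminant over $\fq[T]$ is $D\in\mathcal{D}_n$, up to the square of a unit. Scaling $T$ by a nonsquare shows that there are equally many with the other class of leading coefficient. By the Levi--Delone--Faddeev correspondence \cite[Theorem 3.2]{A1}, the sum in Theorem \ref{cubicthm} is therefore the number of $\GL_2(\fq[T])$-orbits of irreducible binary cubic forms $v=(a,b,c,d)$ whose discriminant is squarefree of degree $n$. As $n$ is odd, irreducible forms with discriminant of degree $n$ have trivial stabiliser.

\subsection{Periodic weights}
As in \cite{Hough}, we count by means of the norm equation, which here is the syzygy
\begin{equation}\label{syzygy}
4h^3-u^2=27a^2\Disc(v),\qquad h=b^2-3ac,\quad u=2b^3-9abc+27a^2d.
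\end{equation}
The Hessian of $v$ has leading coefficient $h$ and discriminant $-3\Disc(v)$. If this has degree $n=2g+1$, then reduction theory shows that the Hessian takes a value of degree at most $g$ at exactly one primitive vector, up to scalars. Thus, each irreducible orbit contains exactly $(q-1)^2$ classes of forms with $\deg h\leq g$, modulo the substitutions $x\mapsto x+ty$.

For an invariant function $\phi\geq0$, let $\mathsf{N}(\phi;n)$ be its sum over the irreducible orbits with discriminant of degree $n$. Let $\mathsf{N}^*(\phi;n)$ be $(q-1)^{-2}$ times its sum over all classes with discriminant of degree $n$, $\deg h\leq g$ and $a\neq0$. These differ only by the contribution of reducible forms. If $\phi$ is periodic, we write $\phi_a$ for its mean over $(b,c,d)$, and $\overline\phi$ for its mean over all four coefficients. We also put $Z_\phi(z)=\sum_{a\text{ monic}}\phi_az^{\deg a}$, which is a rational function.

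\begin{lemma}\label{periodiclemma}
If $\phi$ is periodic modulo a polynomial $M$ of degree at most $n/4$, then
\begin{equation*}
\mathsf{N}^*(\phi;n)=\frac{q^{n+1}}{q-1}\,\overline\phi+\frac{q^{n+1}}{3}\sum_{\rho^3=1/q}\rho^{g+1}(1+\rho)^2Z_\phi(\rho)+\mathcal{O}\big(\phi_0\,q^{3n/4}\big).
\end{equation*}
\end{lemma}
\begin{proof}
Fix $a$ of degree $k$ and let $m=\deg h$. A class is determined by $b$ modulo $a$, then by $h\equiv b^2\bmod a$, and then by $u$ in a fixed residue class modulo $a^2$. Since $n+2k$ is odd, \eqref{syzygy} leaves two possibilities.
\begin{itemize}
\item We have $3m=n+2k$ and $\deg u<3m/2$. This gives $(q-1)q^{n-(m-1)/2}$ classes.
\item We have $3m>n+2k$, with $m$ even, $h$ is a square in $\fq((1/T))$, and $u\mp2h^{3/2}$ has degree $n+2k-3m/2$. This gives $(q-1)^2q^{n-m/2}$ classes.
\end{itemize}
In particular, $k\leq k_1:=\lfloor(g-1)/2\rfloor$. In both cases, $c$ runs over a union of intervals of length $q^{m-k}$, and $d$ runs over a bounded number of intervals of length at least $q^{n-3m/2}$. Both lengths exceed $q^{n/4}$, so $(c,d)$ is equidistributed modulo $M$. Letting $b$ run modulo $aM$, we see that the mean of $\phi$ over these classes is $\phi_a$.

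Put $\gamma(i)=\frac13\sum_\rho\rho^{i+1}(1+\rho)^2$. This equals $2q^{-\lfloor i/3\rfloor-1}$ if $i\equiv1\bmod3$, and $q^{-\lfloor i/3\rfloor-1}$ otherwise. Summing the geometric series over $m\leq g$ gives
\begin{equation*}
\mathsf{N}^*(\phi;n)=q^{n+1}\sum_{\substack{a\text{ monic}\\ \deg a\leq k_1}}\phi_a\left(\gamma(g+\deg a)-q^{-\lfloor g/2\rfloor-1}\right).
\end{equation*}
As $\deg M\leq k_1+1$, we have for $\abs{qz}>1$ that $\sum_{\deg a\leq k_1}\phi_az^{\deg a}=Z_\phi(z)+\overline\phi\sum_{k=-\infty}^{k_1}(qz)^k$. We also have $(q-1)\sum_{\deg a\leq k_1}\phi_a=q^{k_1+1}\overline\phi-\phi_0$. It remains to check that
\begin{equation*}
\sum_{k=-\infty}^{k_1}q^k\gamma(g+k)-\frac{q^{k_1-\lfloor g/2\rfloor}}{q-1}=\frac1{q-1}.
\end{equation*}
This holds because the sum equals $(q+1)/(q^2-q)$ for even $g$, and $2/(q-1)$ for odd $g$.
\end{proof}

Let $\tau_P(v)$ be $1$ if $v$ is zero or has a triple root modulo $P$, and $0$ otherwise. Let $\omega_P(v)$ be the number of simple roots of $v$ in the projective line modulo $P$. We extend both multiplicatively to monic squarefree polynomials, which we denote by $e$ and $f$ in this section.

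\begin{lemma}\label{taillemma}
The number of reducible classes counted by $\mathsf{N}^*(1;n)$ is $\ll X^{3/4+\epsilon}$. Moreover, for $i\geq0$,
\begin{equation*}
\sum_{\deg e\geq i}\mathsf{N}^*(\tau_e;n)\ll X^{1+\epsilon}q^{-i}+X^{3/4+\epsilon}.
\end{equation*}
\end{lemma}
\begin{proof}
We may fix $k$ and $m$ as above. Choose the representative for which $bc-9ad$ has degree less than $m$, so that the last coefficient of the Hessian has degree $n-m$. Then \eqref{syzygy} for the reversed form gives $\deg d\leq n-3m/2$. From $u=2bh-3a(bc-9ad)$ we obtain $\deg b\leq m/2$, and hence $\deg c\leq m-k$. Thus, there are $\ll q^{3m/2}\leq X^{3/4}$ forms with $d=0$. If $d\neq0$, then there are $\ll q^{(n+m)/2}\leq X^{3/4}$ choices of $(a,b,d)$. The coefficients of a primitive linear factor divide $a$ and $d$, and this factor determines $c$. The first claim follows.

If $\tau_e(v)=1$, then $e$ divides $h$ and $u$, and $e_1=\gcd(a,e)$ divides $b$ and $c$. For each $e_1$, the triples $(a,b\bmod a,c)$ divisible by $e_1$ form a proportion at most $\abs{e_1}^{-3}$. Given such a triple, there are $\ll X^\epsilon$ choices of $e\mid h$, and $d$ is determined modulo $e/e_1$. This leaves a proportion $\ll\abs{e_1}q^{-i}+X^{-1/4}$ of the values of $d$. There are $\ll X$ classes in all, and we conclude by summing over $e_1$.
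\end{proof}

\subsection{Sieving for squarefree discriminants}
We use a variant of the discriminant-reducing sieve of \cite[Section 9]{BST}. The idea of bounding its tail by the Riemann Hypothesis also appears in \cite{A2}.

\begin{proof}[Proof of Theorem \ref{cubicthm}]
If $\tau_P(v)=1$, then $P^2\mid\Disc(v)$. If $\tau_P(v)=0$ and $P^2\mid\Disc(v)$, then $v$ is equivalent to a form $(P^2a,Pb,c,d)$ with $P\nmid c$. Its ring has a unique overring of index $P$, with form $(a,b,c,Pd)$, and it is the subring attached to a simple root of that form; see \cite[Section 3]{A1}. Conversely, every simple root gives such a subring. By inclusion-exclusion, the number of orbits that we seek is
\begin{equation}\label{sieve}
\sum_{(e,f)=1}\mu(e)\mu(f)\,\mathsf{N}(\tau_e\omega_f;n-2\deg f).
\end{equation}

We first treat the range $\abs{e}^4\abs{f}^6>X$. Fix $e$ and an irreducible $v$ with $\tau_e(v)=1$. For $\Re s\geq1/2+\epsilon$, the product $\prod_{P\nmid e}(1-\omega_P(v)\abs{P}^{-s})$ is the reciprocal of the zeta function of the cubic field of $v$, multiplied by a holomorphic function of size $\ll X^\epsilon$. By the Riemann Hypothesis for curves, it is $\ll X^\epsilon$. Hence the sum of $\mu(f)\omega_f(v)$ over $f$ of degree $j$ coprime to $e$ is $\ll q^{j/2}X^\epsilon$. By Lemma \ref{taillemma}, these $f$ contribute
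\begin{equation*}
\ll X^\epsilon q^{j/2}\left(Xq^{-2j}\cdot X^{-1/4}q^{3j/2}+\big(Xq^{-2j}\big)^{3/4}\right)\ll X^{3/4+\epsilon}.
\end{equation*}

In the range $\abs{e}^4\abs{f}^6\leq X$, we replace $\mathsf{N}$ by $\mathsf{N}^*$ and apply Lemma \ref{periodiclemma}. For $\phi=\tau_e\omega_f$, one has
\begin{equation*}
\phi_a=\abs{e}^{-2}\prod_{P\mid f}\big(1-\abs{P}^{-1}\big)\big(1+\mathbf{1}_{P\mid a}\big),\qquad Z_\phi(z)=\frac{\abs{e}^{-2}}{1-qz}\prod_{P\mid f}\big(1-\abs{P}^{-1}\big)\big(1+z^{\deg P}\big).
\end{equation*}
Since $e^2\mid\Disc(v)$, the errors from these two steps total $\ll X^\epsilon\sum_f(X/\abs{f}^2)^{3/4}\ll X^{3/4+\epsilon}$. We may then extend the sums of the main and secondary terms to all coprime $e$ and $f$ with the same error. For the main term, this uses square-root cancellation in $f$ as above. For the secondary term, it suffices to bound the summand by $X^{5/6}\abs{e}^{-2}\abs{f}^{-5/3+\epsilon}$.

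The main term becomes $q^{n+1}(q-1)^{-1}\prod_P(1-\abs{P}^{-2})^2=(1-q^{-1})X$. In the secondary term, replacing $n$ by $n-2\deg f$ introduces the factor $\rho^{5\deg f}$. With $y=\rho^{\deg P}$, the Euler factor at $P$ is therefore
\begin{equation*}
1-y^6-y^5(1-y^3)(1+y)=1-y^5-2y^6+y^8+y^9.
\end{equation*}
As $q\rho(1+\rho)^2/(1-q\rho)=-(1+\rho)/(1-\rho)$, the secondary term is $-C(g)X^{5/6}$.
\end{proof}

\section{The Koszul complex}\label{koszulch}
Let $R=\Omega(V)$, so that $H_{d,n}(R)=H_d(B_n,V^{\otimes n})$, and let $\Pi=H_0(R)$ be the ring of components. Here $n$ may have either parity. We study the generators $K_{p,n}:=\Tor(\Pi)_{p,n}$ of the right $R$-module $\Pi$.

Let $P_s$ be the orthogonal projection of $V^{\otimes n}$ onto the invariants of $B_s$, acting on the first $s$ factors. Identifying coinvariants with invariants, the complex $\Pi\otimes\sT(V)$ has the term $P_sV^{\otimes n}$ in degree $p=n-s$. By \eqref{coprod}, its differential there is $P_{s+1}D_{s+1}$, where
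\begin{equation*}
D_j=1-\sigma_j+\sigma_j\sigma_{j+1}-\dots\pm\sigma_j\cdots\sigma_{n-1}.
\end{equation*}
For $s,p\geq1$, the space $K_{p,n}$ is thus represented by the \emph{harmonic} vectors, namely those $y\in P_sV^{\otimes n}$ with $P_{s+1}D_{s+1}y=0$ and $D_s^*y=0$.

\subsection{Garland's method}
For $1\leq i\leq p$, put $\beta_i=(-1)^{i-1}\sigma_{s+1}\cdots\sigma_{s+i-1}$ and $y_i=\beta_iy$. These vectors lie in $P_sV^{\otimes n}$, have the same norm as $y$, and sum to $D_{s+1}y$. The following identity plays the role of the local-to-global formula in \cite{Garland}.

\begin{lemma}\label{garlandlemma}
For any unitary operators $\sigma_s,\dots,\sigma_{n-1}$ satisfying the braid relations,
\begin{equation*}
\norm{D_s^*y}^2=\frac{p+1}{p}\sum_{i=1}^p\norm{y_i}^2-2\Re\sum_{1\leq j\leq i\leq p}\langle\sigma_sy_i,y_j\rangle.
\end{equation*}
\end{lemma}
\begin{proof}
Write $D_s=\sum_{i=0}^p(-1)^it_i$, with $t_i=\sigma_s\cdots\sigma_{s+i-1}$. We have $t_i\sigma_k=\sigma_{k+1}t_i$ for $s\leq k\leq s+i-2$. For $i>j$, this gives $(-1)^{i+j}t_it_j^{-1}=-\beta_{j+1}^{-1}\sigma_s\beta_i$. Now expand $\langle D_sD_s^*y,y\rangle$.
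\end{proof}

For $y\in P_sV^{\otimes n}$, we may replace $\sigma_s$ in this formula by $\mathcal{A}_s:=P_s\sigma_sP_s$. Let $z$ be the map which adds $a_1-a_2+a_3-a_4$ to each of the first four coordinates $a_1,\dots,a_4$. It is a central element of $\cG_4$.

\begin{lemma}\label{spectrumlemma}
For $s\geq3$, the norm of $\mathcal{A}_s$ on the kernel of $P_{s+1}$ is at most $(3^{(s-1)/2}-1)^{-1}$. Moreover, $\mathcal{A}_3$ and $z$ are commuting normal operators on $P_3V^{\otimes n}$. Each of their joint eigenvalues $(\mu,\nu)$ is a product, over the primes $\ell\mid N$, of pairs from the list
\begin{equation*}
(1,1),\qquad\Big(\frac{-1}{\ell^2-1},1\Big),\qquad\Big(\frac{\zeta}{\ell+1},\zeta^{\pm1}\Big),\qquad\Big(\frac{-\zeta}{\ell-1},\zeta^{\pm1}\Big),
\end{equation*}
where $\zeta$ is a primitive $\ell$th root of unity.
\end{lemma}
\begin{proof}
Put $m=s+1$. Since $\mathcal{A}_s$ belongs to the Hecke algebra of $(\cG_m,\cG_{m-1})$, it suffices to study it on functions on $\cG_m/\cG_{m-1}$, and we may assume that $N=\ell$ is prime. There it is the averaging operator of the directed graph whose edges form the orbit of $(e_{m-1},e_m)$. We describe this graph by Witt's theorem. For a nontrivial additive character $\psi$ of $\mathbb{F}_\ell$, let $\widehat F(u)=\ell^{-k}\sum_{u'}\psi(\langle u,u'\rangle)F(u')$ be the symplectic Fourier transform on $\mathbb{F}_\ell^{2k}$, which is a unitary involution.

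If $m=2k+1$, the vertices are the nonzero vectors of $\mathbb{F}_\ell^{2k}$, with an edge from $u$ to $u'$ when $\langle u,u'\rangle=1$. A function $F$ of mean zero is sent to $\ell^{-k}\sum_{t\neq0}\psi(-t)\widehat F(tu)$. Decomposing under the scalars and estimating Gauss sums, we find that the norm is at most $\ell^{1/2-k}$.

If $m=2k+2$, the vertices are the vectors with $\varepsilon=1$. We write these as pairs $(u,t)\in\mathbb{F}_\ell^{2k}\times\mathbb{F}_\ell$, where $t$ is the coordinate along $\pm b$. The edges are given by $u'\neq u$ and $\langle u,u'\rangle+t'-t=1$, and for $m=4$ the element $z$ shifts $t$ by $\pm1$. On functions independent of $t$, the eigenvalues are $1$ and $-1/(\ell^{2k}-1)$. The function $\psi(-t)F(u)$ is sent to
\begin{equation*}
\psi(-t)\,\psi(-1)\,\frac{\ell^k\widehat F(u)-F(u)}{\ell^{2k}-1}.
\end{equation*}
This gives the eigenvalues $\psi(-1)/(\ell^k+1)$ and $-\psi(-1)/(\ell^k-1)$.
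\end{proof}

\begin{prop}\label{koszulprop}
If $K_{p,n}\neq0$ and $n>0$, then $p\geq2$ and
\begin{equation}\label{genbound}
n-p\leq\max(3,p-1).
\end{equation}
\end{prop}
\begin{proof}
The cases $p=0$ and $p=n$ are immediate, so let $s,p\geq1$ and let $y$ be harmonic. Write $y_i=y_i'+y_i''$ with $y_i'=P_{s+1}y_i$. As $\sum y_i'=0$, we have
\begin{equation}\label{trivialpart}
2\Re\sum_{j\leq i}\langle y_i',y_j'\rangle=\sum_i\norm{y_i'}^2.
\end{equation}
If $\mu_s$ is the norm of $\mathcal{A}_s$ on the kernel of $P_{s+1}$, then Lemma \ref{garlandlemma} gives
\begin{equation*}
\frac{p+1}p\sum_i\norm{y_i}^2\leq\sum_i\norm{y'_i}^2+(p+1)\mu_s\sum_i\norm{y''_i}^2.
\end{equation*}
Hence $y=0$ if $\mu_s<1/p$. For $s\geq4$ we have $3^{(s-1)/2}-1>s$, so this applies whenever $p\leq s$. Finally, if $p=1$, then Lemma \ref{garlandlemma} shows that $\sigma_sy=y$, whence $y=P_{s+1}y=0$.
\end{proof}

\subsection{Six strands}
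The case $(p,n)=(3,6)$ is allowed by \eqref{genbound}, and it is the source of the secondary term. We now show that these generators satisfy many relations as soon as $\abs{A}\geq5$.

\begin{lemma}\label{tracelemma}
Let $1\leq k<\abs{A}$. If a linear form $\xi$ on $V^{\otimes k}$ satisfies $(\xi\otimes1)\Delta_{k,1}=0$, then $\xi=0$.
\end{lemma}
\begin{proof}
The partial trace of the braiding of $V\otimes V$ over the second factor is the identity. Taking the partial trace over the last factor and using \eqref{coprod}, we obtain $\xi\circ(\abs{A}-\Delta_{k-1,1})=0$. But $\Delta_{k-1,1}$ is a sum of $k$ unitary operators, so $\abs{A}-\Delta_{k-1,1}$ is invertible.
\end{proof}

\begin{prop}\label{sixprop}
Suppose that $\abs{A}\geq5$. If a linear form $\xi$ on $K_{3,6}$ satisfies $(\xi\otimes1)\partial=0$ on $K_{4,7}$, then $\xi=0$.
\end{prop}
\begin{proof}
On $A^3$ we use the coordinates $a_1-a_2$, $a_2-a_3$ and $a_1-a_2+a_3$. The group $B_3$ acts on the first two and fixes the third. This identifies $P_3V^{\otimes n}$ with $Q\otimes V^{\otimes(n-2)}$, where $Q=\C[A^2]^{B_3}$, and under this identification $z,\sigma_4,\sigma_5,\dots$ become the standard generators of $B_{n-2}$. Put
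\begin{equation*}
D'=1-zD_4=1_Q\otimes\Delta_{1,n-3}.
\end{equation*}
By coassociativity, $D_4D'=(1-z)\Delta_{2,n-4}$, which is killed by $P_4$. Thus, the image of $D'$ consists of cycles.

We claim that for $n=6$ these cycles span $K_{3,6}$. Otherwise, there is a harmonic $y\neq0$ with $D'^*y=0$. We apply Lemma \ref{garlandlemma} to both $D_3$ and $D'$, and add five times the first identity to the second. This gives
\begin{equation}\label{eight}
8\sum_{i=1}^3\norm{y_i}^2=2\Re\sum_{1\leq j\leq i\leq3}\big\langle(5\mathcal{A}_3+z)y_i,y_j\big\rangle.
\end{equation}
For $\mu\in\C$ with argument $\vartheta\in[-\pi,\pi]$, the largest eigenvalue of the Hermitian form $2\Re\sum_{j\leq i}\mu\,c_i\overline{c_j}$ on $\C^3$ is
\begin{equation*}
r(\mu)=2\abs{\mu}\big(\cos\vartheta+\cos(\vartheta/3)\big)\leq4\abs{\mu}.
\end{equation*}
We split the $y_i$ along the joint eigenspaces in Lemma \ref{spectrumlemma}. On each of these, the right-hand side of \eqref{eight} is at most the following multiple of $\sum\norm{y_i}^2$.
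\begin{itemize}
\item If $\mu=1$, the eigenspace is the image of $P_4$, and the multiple is $6$ by \eqref{trivialpart}.
\item If $\abs{\mu}=1/2$, then $\mu$ has argument $\pm\pi/3$ and $\nu$ has order $3$. The multiple is $5r(\mu)+r(\nu)=\frac32+5\cos\frac\pi9+2\cos\frac{2\pi}9<7.74$.
\item If $\abs{\mu}=1/4$, then $\nu$ has order $3$ or $5$, and $5r(\mu)+r(\nu)\leq7+2\cos\frac{2\pi}5<7.62$.
\item In all other cases $\abs{\mu}\leq1/6$, and $5r(\mu)+r(\nu)\leq22/3$.
\end{itemize}
All four are less than $8$, which proves the claim.

Coassociativity also gives $\partial D'=(D'\otimes1)\Delta_{4,1}$ on $Q\otimes V^{\otimes5}$. Hence $\xi\circ D'=0$ by Lemma \ref{tracelemma} with $k=4$, and so $\xi=0$ by the claim.
\end{proof}

\section{A vanishing line}\label{linech}
In this section and the next, we assume that $\abs{A}\geq5$. The generators in $K_{3,6}$ need not correspond to homology classes of $R$. To remedy this, we kill the classes of the loops around the discriminant locus.

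Let $\Xi\subseteq V^{\otimes2}$ be the kernel of $1-\sigma_1$. It consists of primitive elements of $\sT(V)$. Let $\Xi_3$ be a copy of $\Xi$ in bidegree $(3,2)$, with differential given by the inclusion into $V^{\otimes 2}$, and put
\begin{equation*}
S=\Omega(V\oplus\Xi_3).
\end{equation*}
Then $R\subseteq S$ and $H_0(S)=\Pi$. In this section, $\Tor$ is taken over $S$.

\subsection{Homology in low degree}
\begin{lemma}\label{Sgenlemma}
The generators of $\Pi$ over $S$ satisfy \eqref{genbound}, and the natural map $K_{3,6}\to\Tor(\Pi)_{3,6}$ is surjective.
\end{lemma}
\begin{proof}
We filter $\Pi\otimes\sT(V\oplus\Xi_3)$ by the number $l$ of letters from $\Xi_3$. The corresponding part of $\sT(V\oplus\Xi_3)$ is a Hopf module, and hence a cofree comodule, over $\sT(V)$. Its elements have bidegree $(n'+l,n')$ with $n'\geq2l$. Thus, the graded piece with $l=0$ has homology $K$, and those with $l\geq1$ have homology given by copies of $K$ shifted by such bidegrees. These shifts preserve \eqref{genbound}, and by Proposition \ref{koszulprop} they miss the bidegree $(3,6)$.
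\end{proof}

\begin{lemma}\label{H1lemma}
We have $H_{1,n}(S)=0$ for $n\geq5$.
\end{lemma}
\begin{proof}
The $\Pi$-module $H_1(S)$ is generated by $\Tor(\Pi)_2$, and hence in weights at most $5$. It therefore suffices to treat $n=5$. Put $M=V^{\otimes5}$. The space $H_{1,5}(S)$ is the quotient of $H_1(B_5,M)$ by the images of the $H_1(\langle\sigma_i\rangle,M)$. Dually, we must show that an affine action of $B_5$ with linear part $M^*$ has a fixed point, provided that each $\sigma_i$ has one.

Let $k$ be $3$ or $5$. The square of the full twist in $B_k$ acts trivially on $M^*$ and is central in $B_k$. It thus acts as translation by a $B_k$-invariant vector. The projection of the cocycle to the $B_k$-invariants is a homomorphism on $B_k$ which vanishes on the $\sigma_i$, so this vector is zero. By Brendle, Margalit and Putman \cite[Theorem C]{BMP}, these two elements normally generate the kernel of $B_5\to\Sp_4(\Z)$. The action therefore factors through a subgroup of finite index in $\Sp_4(\Z)$. Such a group has property (T), so every affine isometric action has a fixed point.
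\end{proof}

Let $S'$ be the truncation of $S$ whose homology is $H_0(S)\oplus H_1(S)$, viewed as a right $S$-module. Since $S\to S'$ is an isomorphism on $H_0$ and $H_1$ and is surjective on $H_2$, the only generator of $S'$ of degree $p\leq2$ is the unit. Let $M_1\subseteq S'$ be the submodule $H_1(S)$, placed in degree one. By Lemma \ref{H1lemma}, the complex $M_1\otimes\sT(V\oplus\Xi_3)$ vanishes when $n-p>3$, and its part with $n-p=3$ is $H_{1,4}(S)\otimes\sT(V)$. Together with Lemma \ref{Sgenlemma}, this shows that the generators of $S'$ satisfy \eqref{genbound}. We put
\begin{equation*}
Z=\Tor(S')_{3,6}.
\end{equation*}
All generators other than $Z$ and the unit have $p\geq3$ and $n\leq2p-1$, and hence satisfy
\begin{equation}\label{twofifths}
p-1\geq\tfrac25n.
\end{equation}
The differential of the minimal resolution maps $Z$ to cycles of bidegree $(2,6)$ in $S$. We use this map to multiply by elements of $Z$.

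Let $\fn$ be the two-sided ideal of $H(S)$ generated by $V=H_{0,1}(S)$ and by the classes of nonzero type in $H_{2,6}(S)$.

\begin{prop}\label{relprop}
For every $k\geq1$, we have $Z^kV\subseteq\fn^kV$ in $H(S)$.
\end{prop}
\begin{proof}
We first show that a linear form $\xi$ on $Z$ with $(\xi\otimes1)\partial=0$ is zero. The elements of $H_{1,4}(S)\otimes V^{\otimes3}$ are cycles, on which $\partial$ is given by $\Delta_{2,1}$. By Lemma \ref{tracelemma}, $\xi$ vanishes on the image of $\Tor(M_1)_{3,6}$. The map $\Tor(S')\to\Tor(\Pi)$ is surjective in bidegrees $(3,6)$ and $(4,7)$, since $\Tor(M_1)$ vanishes in bidegrees $(2,6)$ and $(3,7)$. Hence $\xi$ descends to a form on $\Tor(\Pi)_{3,6}$ with the same property. It is zero by Lemma \ref{Sgenlemma} and Proposition \ref{sixprop}.

Let $Z_0$ be the part of $Z$ of type zero. The image of $\partial$, projected to $Z_0\otimes V$, is graded by monodromy and stable under translations. It is therefore of the form $Z_0'\otimes V$, and by the previous paragraph $Z_0'=Z_0$.

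Now let $y$ be a generator of bidegree $(4,7)$. In the minimal resolution, $dy$ is the sum of an element of $S$, the term $\pm\partial y$, and terms $y'\otimes r$ with $y'$ of degree $3$ and $r\in S$ of degree $0$ and weight at least $2$. The equation $d^2y=0$ thus shows that the image of $\partial y$ in $H_{2,7}(S)$ lies in $H(S)V^2\subseteq\fn V$. The components of $\partial y$ of nonzero type also map into $\fn V$. Hence $Z_0V\subseteq\fn V$, and so $ZV\subseteq\fn V$. As $Z\fn=\fn Z$ by \eqref{braidcomm}, the result follows by induction.
\end{proof}

\subsection{A Koszul object}
Decompose the part of nonzero type in $H_{0,2}(S)\oplus H_{2,6}(S)$ into homogeneous simple modules $W_f$. Let $W_1,\dots,W_t$ be those for which $f$ is isotropic. The others satisfy $W_f^3=0$ by \eqref{braidcomm}. Next, for $a\neq b$, the elements $x_ax_b$ and $x_a^2-x_b^2$ of $\Pi$ have no component of type zero. Since $x_a^3=x_a(x_a^2-x_b^2)+(x_ax_b)x_b$, the space $V^3$ lies in the ideal generated by the classes of nonzero type. Using \eqref{braidcomm} to reorder products, we conclude that for every $m$ there is a $k$ with
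\begin{equation}\label{npower}
\fn^k\subseteq\sum_iH(S)\,W_i^m.
\end{equation}

If $\alpha\in W_i$ is a basis vector of type $f$ and $\overline\alpha$ is its image under a reflection, then $\alpha$ and $\overline\alpha$ commute, and $\alpha\overline\alpha$ and $\alpha^N+\overline\alpha^N$ are central. Let $\theta_2,\dots,\theta_r$ be the classes obtained in this way from all the $W_i$. They generate an ideal containing a power of each $W_i$. By \cite[Lemma 3.5]{EVW}, there is a $D\geq1$ such that multiplication by the central element $\theta_1=\sum_ax_a^{2D}$ has finite-dimensional kernel and cokernel on $\Pi$. Every $\theta_i$ lies in $\fn$, and its bidegree satisfies $d\leq n/3$. We define the left $S$-module
\begin{equation*}
\kappa=(\cdots(S/\theta_1)/\theta_2\cdots)/\theta_r.
\end{equation*}

\begin{prop}\label{lineprop}
The module $\kappa$ has a line $(\lambda,c)$ with $1/3<\lambda\leq2/5$.
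\end{prop}
\begin{proof}
By the long exact sequences of the cones, each $\theta_i$ acts nilpotently on $H(\kappa)$. By \eqref{npower}, so does $\fn$. Proposition \ref{relprop} then provides a $k$ such that the composite of the multiplication maps
\begin{equation}\label{tower}
Z^{\otimes k}\otimes V\otimes\kappa\to Z^{\otimes k}\otimes\kappa\to Z^{\otimes(k-1)}\otimes\kappa\to\dots\to\kappa
\end{equation}
is zero on homology. Thus, if $H_{d,n}(\kappa)\neq0$, then the cone of one of these maps has homology in bidegree $(d,n)$.

The cones are $Z^{\otimes j}\otimes(C_Z\otimes_S\kappa)$ for $j<k$, and $Z^{\otimes k}\otimes(C_V\otimes_S\kappa)$, where $C_Z$ and $C_V$ are the cones of $Z\otimes S\to S$ and $V\otimes S\to S$. Now, $C_Z$ is the part of the minimal resolution of $S'$ generated by the unit and $Z$, and the remaining generators satisfy \eqref{twofifths}. Similarly, $C_V$ is part of the minimal resolution of $\C$. There the remaining generators have $p\geq n\geq2$, so they also satisfy \eqref{twofifths}. Moreover, $S'\otimes_S\kappa$ and $\C\otimes_S\kappa$ have finite-dimensional homology, by Lemma \ref{H1lemma} and the choice of $\theta_1$.

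It follows that if $n$ is large and $H_{d,n}(\kappa)\neq0$, then $H_{d-d',n-n'}(\kappa)\neq0$ for some
\begin{equation*}
(d',n')=(2j+p-1,\,6j+m),\qquad 0\leq j\leq k,\quad m\geq1,\quad p-1\geq\tfrac25m.
\end{equation*}
All of these pairs satisfy $d'\geq\lambda n'$, where $\lambda=(2k+2/5)/(6k+1)>1/3$. The proposition follows by induction on $n$.
\end{proof}

\section{New tensors}\label{newch}
\subsection{Local nilpotence}
Let $M=Y_1\otimes\dots\otimes Y_k$ be a tensor product of YD modules. The free group $F_k$ acts on $W_f\otimes M$ by moving the first strand around the others. We call $y\in M$ \emph{new} if, for every isotropic $f\neq0$, the subspace $W_f\otimes y$ maps to zero in the coinvariants $(W_f\otimes M)_{F_k}$.

The new tensors form a YD submodule, since they are the common kernel of maps of YD modules. They are preserved by braids, because $B_k$ normalises $F_k$. They are preserved by a map of YD modules from one $Y_i$ to a tensor product, because such a map intertwines $F_k$ with a subgroup of the larger free group. For the same reason, $y\otimes y'$ is new when $y$ is, and by braiding so is $y'\otimes y$. Consequently, the new tensors form a differential ideal in every $\Omega(Y)$, and the map in Lemma \ref{substlemma} respects these ideals.

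\begin{lemma}\label{newlemma}
For odd $n$, the subspace $\cN_A\subseteq\C[L\otimes A]\subseteq V^{\otimes n}$ consists of new tensors.
\end{lemma}
\begin{proof}
Let $w$ have type $f=(a,\chi)$. Moving $w$ once around two adjacent letters sends
\begin{equation*}
w\otimes x_b\otimes x_c\longmapsto\chi(2(b-c))\,w\otimes x_{b+a}\otimes x_{c+a}.
\end{equation*}
In positions $i$ and $i+1$, this defines an operator $\Theta_i(f)$ on $V^{\otimes n}$ which restricts to $\Theta(h_i,f)$, and $\Theta_i(-f)$ is its inverse. Conjugating by the braid that moves $W_f$ past the first $i-1$ letters, we see that $W_f\otimes(1-\Theta_i(f))V^{\otimes n}$ maps to zero in the coinvariants. The orthogonal complement of $\cF_f$ in $\cF$ is the sum of the images of the operators $1-\Theta(h_i,f)$, and the lemma follows.
\end{proof}

Let $\Xi_2$ be a copy of $\Xi$ in bidegree $(2,2)$, with zero differential. Let $S_j$ be the part of $\Omega(V\oplus\Xi_3\oplus\Xi_2)$ with exactly $j$ letters from $\Xi_2$, and let $J_j\subseteq S_j$ be its new part. Both are left $S$-modules. We call an $S$-module \emph{torsion} if each $\theta_i$ acts locally nilpotently on its homology.

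\begin{prop}\label{nilprop}
The modules $J_j$ are torsion.
\end{prop}
\begin{proof}
By \eqref{npower}, it suffices to show that $W^m$ annihilates $H_d(J_j)$ for $m>2d$, where $W$ is one of the $W_i$. We lift $W$ to cycles, say of degree $d_0$, and apply Lemma \ref{substlemma} with $m$ copies of $W$. For a cycle $y\in J_j$, the product $w_1\cdots w_my$ is the image of the new cycle $[w_1|\cdots|w_m]\,y$. It is therefore enough to show that the new part of $\Omega'$ has no homology in degrees below $md_0+m/2$.

After removing the differential of the tensor algebra, this new part is a sum of Fox--Neuwirth complexes whose coefficients have degree at least $md_0$. We pass to pure braid groups. Thus, let $M$ be the new part of $W^{\otimes m}\otimes Y_1\otimes\dots\otimes Y_k$, and let $\mathcal{U}$ be a disc with $k$ punctures. By the Hochschild--Serre spectral sequence, it suffices to prove that the space of $m$ distinct ordered points of $\mathcal{U}$ has no cohomology with coefficients in $M^*$ below degree $m/2$.

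The braiding of $W\otimes W$ is the exchange of factors. Hence the local system extends to $\mathcal{U}^m$, and the new part of any product $W\otimes M'$ is the tensor product of $W$ with the new part of $M'$. By the definition of a new tensor and semisimplicity, $M$ then has no coinvariants under the first factor of $\pi_1(\mathcal{U})^m$. By symmetry, the same holds for every factor.

We now use the Leray spectral sequence of the inclusion of the configuration space into $\mathcal{U}^m$; see \cite{Totaro}. Its $b$th row is a sum of cohomology groups, with coefficients in $M^*$, of partial diagonals $\mathcal{U}^{m-b}$. On such a diagonal, at least $m-2b$ of the coordinates are not identified with any other. The monodromy is finite, so the K\"unneth formula shows that this cohomology vanishes below degree $m-2b$. Every nonzero term therefore has total degree at least $\max(b,m-b)\geq m/2$.
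\end{proof}

\subsection{Descent to the braid group}
We recall the construction of local cohomology; see \cite{BIK}. For a left $S$-module $M$, let $\Gamma_iM$ be the fibre of $M\to M[\theta_i^{-1}]$, and put $\Gamma=\Gamma_r\cdots\Gamma_1$. This functor is exact and commutes with direct sums. The map $\Gamma M\to M$ is an isomorphism if $M$ is torsion. In general, its cone $\mathrm{L}M$ is an iterated extension of modules on which some $\theta_i$ is invertible, so there are no nonzero derived maps from a torsion module to $\mathrm{L}M$.

Finally, $\Gamma S$ is built, by extensions and sequential homotopy colimits, from copies of $\kappa$ shifted by $(-r,0)$ and by negative multiples of the bidegrees of the $\theta_i$. Let $(\lambda,c)$ be as in Proposition \ref{lineprop}. As the $\theta_i$ satisfy $d\leq n/3<\lambda n$, the module $\Gamma S$ has the line $(\lambda,c+r)$. For the same reason, every module with a line of slope $\lambda$ is torsion.

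\begin{proof}[Proof of Theorem \ref{topthm}]
In the derived category of left $R$-modules, let $\mathcal{L}$ be the localising subcategory generated by the shifts of $\kappa$. It contains $\Gamma M$ for every $S$-module $M$, and hence every torsion $S$-module. The inclusion of $\mathcal{L}$ has an exact right adjoint $\Gamma_R$, by Brown representability \cite{Neeman}.

We first show that $\Gamma_RM=\Gamma M$ for every $S$-module $M$. Filter $S$ by the number $l$ of letters from $\Xi_3$. An element with $l$ such letters and at most $l$ blocks has $d\geq n$. By Lemma \ref{markedlemma}, the same holds for the generators of $S$ as a right $R$-module. Thus, $S\otimes_R\kappa$ has the line $(\lambda,c)$ and is torsion. It follows that
\begin{equation*}
\mathrm{RHom}_R(\kappa,\mathrm{L}M)=\mathrm{RHom}_S(S\otimes_R\kappa,\mathrm{L}M)=0.
\end{equation*}
Hence $\Gamma_R\mathrm{L}M=0$, which proves the assertion.

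An element of $S_j$ with at most $j$ blocks has $d\geq n/2$. By Lemma \ref{markedlemma} again, $\Gamma_RS_j=\Gamma S_j$ has the line $(\lambda,c+r)$, for every $j$.

We now give $\sT(V\oplus\Xi_3\oplus\Xi_2)$ another differential, which sends the copy of $\xi\in\Xi$ in $\Xi_3$ to $\xi$ minus its copy in $\Xi_2$. Let $\widetilde R$ be the resulting cobar construction. The inclusion $R\to\widetilde R$ has a retraction, which sends $\Xi_3$ to zero and $\Xi_2$ to $\Xi$. Let $\widetilde R_k$ be the quotient of $\widetilde R$ by the subcomplex of elements with more than $k$ letters from $\Xi_2$, and let $\widetilde J_k$ be its new part. These are left $R$-modules with finite filtrations, whose graded pieces are the $S_j$ and the $J_j$, respectively. Therefore $\Gamma_R\widetilde R_k$ has the line $(\lambda,c+r)$, and $\widetilde J_k\in\mathcal{L}$ by Proposition \ref{nilprop}.

Let $J$ be the new part of $R$. The map $J\to\widetilde R_k$ factors through $\widetilde J_k$, and hence through $\Gamma_R\widetilde R_k$. It is thus zero on $H_{d,n}$ for $d<\lambda n-c-r$. On the other hand, it is injective on $H_{d,n}$ if $k\geq n$. Indeed, $H(J)\to H(R)$ is injective by semisimplicity, $H(R)\to H(\widetilde R)$ is injective by the retraction, and $\widetilde R=\widetilde R_k$ in weight $n$. We conclude that $J$ has the line $(\lambda,c+r)$. By Lemma \ref{newlemma}, $H_d(B_n,\cN_A)$ is a direct summand of $H_{d,n}(J)$.
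\end{proof}

\section{Computing the moments}\label{momentch}
We return to odd $n=2g+1$, and we no longer assume that $\abs{A}\geq5$. The group of symplectic similitudes of $L/NL$ acts on $\cF=\C[L\otimes A]$ by permuting the basis.

\subsection{Isotropic subgroups}
By \eqref{Thetadef}, the operators $\Theta(h,(a,\chi))$ and $\Theta(h',(a',\chi'))$ commute up to the scalar
\begin{equation}\label{heisenberg}
\big(\chi(a')\chi'(a)\big)^{2\langle h',h\rangle}.
\end{equation}
We call a subgroup $I\subseteq E$ isotropic if all of its elements are. Then $\chi(a')\chi'(a)=1$ for any two of them. Let $\cF_I=\bigcap_{f\in I}\cF_f$, and let $\cN_I$ be the orthogonal complement in $\cF_I$ of all $\cF_{I'}$ with $I'\supsetneq I$ isotropic. By descending induction, $\cF$ is the sum of the $\cN_I$.

Let $A_1\subseteq A$ be the annihilator of $I\cap\widehat A$, and let $A_2\subseteq A_1$ be the projection of $I$ to $A$. Then $\abs{A_1/A_2}=\abs{A}/\abs{I}$, and $I$ determines a bicharacter on $A_2\times A_1$ which is alternating on $A_2$. As $N$ is squarefree, $A_2$ is a direct summand, so this extends to an alternating bicharacter $\beta$ of $A_1$. We have
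\begin{equation}\label{Iparam}
I=\big\{(a,\chi):a\in A_2,\ \chi|_{A_1}=\beta(a,\cdot)\big\}.
\end{equation}
Conversely, every triple $(A_1,A_2,\beta)$ defines an isotropic subgroup by \eqref{Iparam}. If $A_1/A_2$ is cyclic, then $\beta$ is determined by $I$.

\begin{lemma}\label{subquotlemma}
There is an isomorphism $\cN_I\cong\cN_{A_1/A_2}$ which commutes with every similitude whose multiplier $c$ satisfies $\beta^c=\beta$. A similitude with arbitrary multiplier $c$ maps the space attached to $(A_1,A_2,\beta^c)$ onto the space attached to $(A_1,A_2,\beta)$.
\end{lemma}
\begin{proof}
Define a symmetric bicharacter on $L\otimes A_1$ by $\mathcal{B}(h\otimes a,h'\otimes a')=\beta(a,a')^{\langle h',h\rangle}$, and put $e_\beta(u)=\mathcal{B}(u,u)$. Then
\begin{equation*}
e_\beta(u+h\otimes a)=e_\beta(u)\,\beta\big(a,2\langle u,h\rangle\big).
\end{equation*}
Invariance under $I\cap\widehat A$ means being supported on $L\otimes A_1$. It follows that the vectors $\sum_{u\in\overline u}e_\beta(u)[u]$, where $\overline u$ runs over the cosets in $L\otimes(A_1/A_2)$, form an orthogonal basis of $\cF_I$ with equal norms.

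An element of $E$ lying in an isotropic subgroup containing $I$ has the form $(a,\chi)$, with $a\in A_1$ and $\chi|_{A_1}=\beta(a,\cdot)\chi'$ for a character $\chi'$ of $A_1/A_2$ such that $\chi'(a)=1$. Conversely, all such elements occur. In our basis, $\Theta(h,(a,\chi))$ acts as $\Theta(h,(a,\chi'))$. This identifies $\cN_I$ with $\cN_{A_1/A_2}$. The remaining claims follow from $e_\beta(\gamma u)=e_{\beta^c}(u)$, for $\gamma$ of multiplier $c$.
\end{proof}

\begin{lemma}\label{directlemma}
If $g$ is large in terms of $A$, then $\cF=\bigoplus_I\cN_I$.
\end{lemma}
\begin{proof}
Let $\pi_f$ and $\pi_I$ be the orthogonal projections onto $\cF_f$ and $\cF_I$, and let $I\neq I'$. If $I+I'$ is isotropic, then $\pi_I\pi_{I'}=\pi_{I+I'}$ by \eqref{heisenberg}, so $\cN_I$ and $\cN_{I'}$ are orthogonal. Otherwise, there are $f\in I$ and $f'\in I'$ for which $\chi(a')\chi'(a)$ has order $k\geq3$. By \eqref{heisenberg}, $\pi_f\Theta(h,f')\pi_f=0$ unless $h\in kL$. Averaging over $h$ gives $\norm{\pi_f\pi_{f'}\pi_f}\leq3^{-2g}$. Hence unit vectors from distinct $\cN_I$ have inner product at most $3^{-g}$ in absolute value. The number of subgroups is independent of $g$, so the sum is direct for large $g$.
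\end{proof}

\subsection{The trace formula}
\begin{proof}[Proof of Theorem \ref{mainthm}]
We may assume that $g$ is large. For $D\in\mathcal{D}_n$, the group $\Cl(D)$ is the group of $\fq$-points of the Jacobian of $y^2=D$. The $N$-torsion of these Jacobians forms a local system on the smooth $n$-dimensional variety $\mathrm{Conf}_n$ of monic squarefree polynomials, with fibre $L/NL$. By the Weil pairing, the Frobenius element $\gamma_D$ is a similitude with multiplier $q^{\pm1}$. Its trace on $\cF$ is its number of fixed points on $L\otimes A$, which is $\#\Hom(\Cl(D),A)$.

We compute this trace using Lemma \ref{directlemma}. Let $\mathcal{Q}$ be the sum of the $\cN_I$ with $\abs{A}/\abs{I}\geq5$, which is stable under all similitudes. The other summands correspond bijectively to the triples $(A_1,A_2,\beta)$ with $\abs{A_1/A_2}\in\{1,3\}$. By Lemma \ref{subquotlemma}, they are permuted by $\gamma_D$, and the fixed ones are those with $\beta^{q-1}=1$. For each $A_1$, there are $w(A_1)$ such $\beta$, and $(\abs{A_1[3]}-1)/2$ subgroups of index three.

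A fixed summand with $A_2=A_1$ contributes $1$. The space $\cN_{\Z/3\Z}$ is the complement in $\C[L/3L]$ of the two invariant vectors $[0]$ and $\sum_u[u]$. Hence a fixed summand with $\abs{A_1/A_2}=3$ contributes $\abs{\Cl(D)[3]}-2$. Altogether,
\begin{equation}\label{traceid}
\#\Hom(\Cl(D),A)=\sum_{A_1\subseteq A}w(A_1)\left(1+\frac{\abs{A_1[3]}-1}{2}\big(\abs{\Cl(D)[3]}-2\big)\right)+\mathrm{tr}(\gamma_D\mid\mathcal{Q}).
\end{equation}

We view $\mathcal{Q}$ as a lisse sheaf with finite monodromy on $\mathrm{Conf}_n$. The cover which trivialises it lifts to characteristic zero, and the ordered configuration space has a smooth compactification over $\Z$ whose boundary has relative normal crossings. The geometric cohomology of $\mathcal{Q}$ is therefore the same as over $\C$; see \cite[Proposition 7.7]{EVW}. By Poincar\'e duality, its compactly supported cohomology in degree $2n-d$ has the dimension of $H_d(B_n,\mathcal{Q})$.

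By Lemma \ref{subquotlemma} and Theorem \ref{topthm}, this space vanishes for $d<\lambda n-c$, where $\lambda>1/3$ and $c$ depend only on $A$. By the Fox--Neuwirth complex, the sum of the dimensions over all $d$ is at most $(2\abs{A})^n$. By Deligne \cite{Deligne}, the Frobenius eigenvalues in degree $2n-d$ have absolute value at most $q^{n-d/2}$. The Grothendieck--Lefschetz trace formula now gives
\begin{equation*}
\sum_{D\in\mathcal{D}_n}\mathrm{tr}(\gamma_D\mid\mathcal{Q})\ll(2\abs{A})^nX^{1-\lambda/2}\leq X^{5/6-\delta},
\end{equation*}
where $\delta=(\lambda-1/3)/4$, provided that $q^\delta\geq2\abs{A}$.

Finally, we sum \eqref{traceid} over $\mathcal{D}_n$, which has $(1-q^{-1})X$ elements. By Theorem \ref{cubicthm}, the sum of $\abs{\Cl(D)[3]}-2$ is $-C(g)X^{5/6}+\mathcal{O}(X^{3/4+\epsilon})$. Since $\#\Hom(\Cl(D),A)=\sum_{A_1\subseteq A}\#\Sur(\Cl(D),A_1)$, the theorem follows by induction on $\abs{A}$.
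\end{proof}

\end{document}
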